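\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,tikz}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hex}{\mathsf{Hex}}
\newcommand{\Oct}{\mathsf{Oct}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[The sandpile identity on rectangular grids]{The Abelian sandpile model on rectangular grids --- The shape of the identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit shape of the identity of the sandpile group on rectangular grids of every aspect ratio. The shape is an explicit tiling, generated by two subdivision rules and governed by the real root $\ell$ of $2\ell^3+3\ell^2+\ell=2$. We prove that the identity on a square grid of even side $N$ has a central square consisting entirely of 2s, of side $(1-\ell+o(1))N$, where $1-\ell=0.41684\ldots$. We also prove that the identity for side $N+1$ is obtained from it by inserting a cross. Both phenomena were observed in the 1990s. For long rectangles we find the exact aspect ratio, $1.3627\ldots$, beyond which a central band of 2s appears.
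\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper we describe the identity of the sandpile group of a large rectangular grid. The recurrent configurations of the Abelian sandpile model (ASM) on a graph form a group, and its identity is the one recurrent configuration that differs from the empty configuration by topplings (definitions are in Section~\ref{sec:defs}). On a square grid it shows a square of height 2 in the middle of a fractal arrangement of patches. The picture goes back to Creutz~\cite{creutz}, and explaining it is one of the oldest problems about the model; see \cite{drsv,hlmppw,lp}.

On some graphs every recurrent configuration can be written down. Dukes, Selig, Smith and Steingr\'imsson~\cite{dsss} do this for Ferrers graphs, by following the order in which vertices topple in Dhar's burning algorithm. No such classification is available for grids. For these, Pegden and Smart~\cite{ps,ps2} showed that rescaled sandpiles converge to solutions of a nonlinear partial differential equation, and Levine, Pegden and Smart~\cite{lps1,lps2} identified the equation in terms of an Apollonian circle packing. That theory characterizes the limit of the identity only implicitly. Moreover, a weak limit cannot show that a region is free of defects.

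We find the limit explicitly. To do so we introduce a family of \emph{octagons} in $\RR^4$, indexed by pairs of Farey neighbors, together with a rule that subdivides an octagon into smaller octagons, hexagons and triangles. The rule closes up because of the equation
\begin{equation}\label{eq:cubic}
2\ell^3+3\ell^2+\ell=2,\qquad \ell=0.58315\ldots.
\end{equation}
The triangles project to a tiling of the rectangle. Each tile is labeled by a circle of the Apollonian packing, and on a tile whose circle has radius $r$ the limiting density of the identity is $2+r$ (Theorem~\ref{thm:limit}). On a square, the mean height tends to $2.3296\ldots$.

We then return to the finite grid and prove statements that hold site by site. On a square of even side $N$ the identity equals 2 throughout a central square of side $(1-\ell+o(1))N$, and the constant is best possible. The corresponding block in a rectangle flattens as the aspect ratio increases to
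\begin{equation}\label{eq:wstar}
w_*=\frac{1+2\ell-\ell^2}{1+\ell^2}=1.3627\ldots,
\end{equation}
and beyond $w_*$ it gives way to a band of 2s of full height (Theorem~\ref{thm:block}). We also prove the observation of Dhar, Ruelle, Sen and Verma~\cite{drsv} that the identity on a square of side $2m+1$ consists of the four quarters of the identity for side $2m$, separated by a cross (Theorem~\ref{thm:cross}).

The sections are arranged as follows. Section~\ref{sec:defs} has the definitions, an account of earlier work, and the one deep result we rely on, which is the main theorem of \cite{lps2}. In Section~\ref{sec:cross} we give two comparison principles and use them to relate squares of odd and even side. In Section~\ref{sec:tiling} we construct the tiling, and in Section~\ref{sec:limit} we show that it is the limit of the identity. Section~\ref{sec:block} deals with the central block.

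\section{Definitions and Background}\label{sec:defs}

\subsection{The sandpile model on grids}\label{sec:asm}

Let $M\ge N\ge1$, and put $X=(M+1)/2$ and $Y=(N+1)/2$. We center the $M\times N$ grid at the origin, so that its set of \emph{sites} is
$$V=\{(x,y)\in(X+\ZZ)\times(Y+\ZZ)~:~|x|<X,\ |y|<Y\}.$$
For a set $U$ of lattice points, $\partial U$ is the set of points outside $U$ with a neighbor in $U$, and $\deg_U(z)$ is the number of neighbors of $z$ in $U$. The Laplacian is $\Delta u(z)=\sum_{z'\sim z}(u(z')-u(z))$.

A configuration assigns a non-negative height to every site, and it is \emph{stable} if all heights are at most 3. A site of greater height \emph{topples} by sending a grain to each of its four neighbors, and grains sent to $\partial V$ are lost. The stable configurations that can be reached from every configuration by adding grains and toppling are \emph{recurrent}. Given an integer-valued function $c$, a finite non-empty set $S$ is \emph{forbidden} for $c$ if $c(z)<\deg_S(z)$ for all $z\in S$.

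\begin{prop}[\cite{dhar}; see also \cite{hlmppw}]\label{pro:dhar}
A stable configuration is recurrent if and only if no subset of $V$ is forbidden for it. The recurrent configurations form a group under addition followed by stabilization. Its identity $I=I_{M,N}$ is the only recurrent configuration of the form $\Delta u|_V$ with $u$ integer-valued and zero outside $V$.
\end{prop}

We call this $u$ the \emph{potential}. By uniqueness, $I$ and $u$ have all the symmetries of the grid. Since $0\le\Delta u\le3$ on $V$, the ordinary maximum principle gives
\begin{equation}\label{eq:apriori}
-\tfrac32\min(X^2-x^2,\,Y^2-y^2)\le u(x,y)\le0\qquad\text{on }V.
\end{equation}

\begin{example}\label{ex:small}
The potential of the $4\times4$ grid, the identity $I_{4,4}$ and the identity $I_{5,5}$ are
$$
\begin{matrix}-2&-3&-3&-2\\-3&-4&-4&-3\\-3&-4&-4&-3\\-2&-3&-3&-2\end{matrix}
\qquad\qquad
\begin{matrix}2&3&3&2\\3&2&2&3\\3&2&2&3\\2&3&3&2\end{matrix}
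\qquad\qquad
\begin{matrix}2&3&2&3&2\\3&2&1&2&3\\2&1&0&1&2\\3&2&1&2&3\\2&3&2&3&2\end{matrix}
$$
\end{example}

\subsection{Earlier work on the identity}\label{sec:earlier}

The work closest to ours is the following.
\begin{itemize}
\item Dhar, Ruelle, Sen and Verma~\cite{drsv} record, from computations, the central square and the relation between odd and even sides.
\item Le Borgne and Rossin~\cite{lbr} prove that a sufficiently elongated rectangle has a central band of 2s.
\item Caracciolo, Paoletti and Sportiello~\cite{cps} determine the identity on certain directed variants of the square lattice, and Melchionna~\cite{melchionna} treats special ellipses.
\item Ostojic~\cite{ostojic} proposed describing sandpile patterns by piecewise quadratic functions. Levine, Pegden and Smart~\cite{lps1} construct such functions on \emph{Apollonian triangulations}. The hexagon rule of Section~\ref{sec:hex} is their construction in other coordinates.
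\item Pegden and Smart~\cite{ps2} prove that the periodic patterns inside patches are stable. They apply this to an explicit solution on the square, for the variant of our problem in which the bound 3 on the heights is replaced by 2.
\item Sportiello~\cite{sportiello} has announced in lectures a description of the limit shape of the identity. We know of no published proof, and we have not been able to compare the two descriptions in detail. The shape and the constant $\ell$ may well have been predicted there; our claim is to the proof.
\end{itemize}

\subsection{Circles and matrices}\label{sec:circles}

The \emph{band packing} $\BB$ is a family of lines and circles in $\CC$. Start from the lines $\Re\zeta=2j$ and the unit circles centered at $2j+1+2ki$, for $j,k\in\ZZ$. An \emph{interstice} is a bounded curvilinear triangle between three mutually tangent members of the family. Inscribe a circle in every interstice, and repeat indefinitely. The resulting open discs are disjoint from each other and from the lines, and $\BB$ is symmetric in both coordinate axes.

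For $\zeta\in\CC$ and $r\in\RR$ let
$$A(\zeta,r)=\frac12\begin{pmatrix}r+\Re\zeta&\Im\zeta\\ \Im\zeta&r-\Re\zeta\end{pmatrix}.$$
This matrix has trace $r$, and it acts on $p=x+iy$ by $p\mapsto(rp+\zeta\bar p)/2$. If $C$ is the circle with center $\zeta$ and radius $r=r(C)$ we write $A_C=A(\zeta,r)$. Let $\one$ be the identity matrix. We say that a symmetric matrix $A$ is \emph{admissible} if there is a function $o:\ZZ^2\to\ZZ$ with
$$\Delta o\le3\qquad\text{and}\qquad |z|^{-2}\Big(o(z)-\tfrac12z^T(\one+A)z\Big)\to0\quad\text{as }|z|\to\infty.$$

\begin{theorem}[\cite{lps2}, Theorem 1.1]\label{thm:lps}
Let $r>0$. Then $A(\zeta,r)$ is admissible if and only if the disc with center $\zeta$ and radius $r$ is contained in the disc bounded by some circle of $\BB$.
\end{theorem}

In \cite{lps2} this is stated with the bound $\Delta o\le1$ and without the term $\one$; the two forms differ by the function $\binom{x+1}2+\binom{y+1}2$. The inclusion of discs is expressed there by saying that $A_C-A(\zeta,r)$ is positive semidefinite.

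\begin{corollary}\label{cor:extreme}
Let $A$ be $0$, or $\operatorname{diag}(-1,1)$, or $A_C$ for a circle $C\in\BB$. Then $A$ is admissible, and $A+\varepsilon\one$ is not admissible for any $\varepsilon>0$.
\end{corollary}

\begin{proof}
For the first two matrices take $o=\binom{x+1}2+\binom{y+1}2$ and $o=y^2$. The disc belonging to $A+\varepsilon\one$ is centered on a line of $\BB$ in these two cases, and it properly contains a disc of $\BB$ in the third.
\end{proof}

\section{Comparing potentials, and squares of odd side}\label{sec:cross}

\subsection{Two comparison principles}

Part (a) of the next lemma is a form of the well-known least action principle.

\begin{lemma}\label{lem:compare}
Let $U$ be a finite non-empty set of lattice points, and let $\psi,\varphi$ be integer-valued on $U\cup\partial U$.
\begin{enumerate}
\item[(a)] Suppose that no subset of $U$ is forbidden for $\Delta\psi$, that $\Delta\varphi\le3$ on $U$, and that $\psi\le\varphi$ on $\partial U$. Then $\psi\le\varphi$ on $U$.
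\item[(b)] If $\Delta\psi\le1$ on $U$ then $\min_{\partial U}\psi\le\min_U\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) fails, the set $S$ where $\psi-\varphi$ is largest lies in $U$. For $z\in S$ we have $\Delta\psi(z)\le\Delta\varphi(z)-(4-\deg_S(z))<\deg_S(z)$, so $S$ is forbidden. If (b) fails, the set where $\psi$ is smallest lies in $U$. Its lexicographically last point has two neighbors with larger values, so $\Delta\psi\ge2$ there.
\end{proof}

Suppose $M$ and $N$ are even, so that all coordinates are half-integers. The function $q(x)=(x^2-\frac14)/2$ is then integer-valued with second difference 1, and we define the \emph{reduced potential} on $V\cup\partial V$ by
$$v(x,y)=u(x,y)-q(x)-q(y).$$
Thus $I=2+\Delta v$. On each side of $\partial V$, the function $v$ decreases strictly from the middle towards the corners.

\begin{lemma}\label{lem:paths}
Every $z\in V$ is joined through $V$ to $\partial V$ by a path on which $v\le v(z)$, and also by a path on which $v\ge v(z)$.
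\end{lemma}

\begin{proof}
For the first path, apply Lemma~\ref{lem:compare}(b) to the component $U$ of $z$ in $\{z'\in V:v(z')\le v(z)\}$. It gives a point of $\partial U$ with $v\le v(z)$, and such a point lies in $\partial V$. For the second, let $U$ be the component of $z$ in $\{z'\in V:v(z')\ge v(z)\}$. If $v<v(z)$ on all of $\partial U$, then Lemma~\ref{lem:compare}(a) with $\psi=u$ and $\varphi=q(x)+q(y)+v(z)-1$ gives a contradiction at $z$.
\end{proof}

We will combine this with the fact that two paths in a plane graph share a vertex if their endpoints alternate around the outer face.

\subsection{Inserting a cross}

In this subsection $M=N=2m$. For $|x|<X$ put $D(x)=u(x,\frac32)-u(x,\frac12)$.

\begin{lemma}\label{lem:D}
We have $D(x)\in\{0,1\}$ for all $x$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:compare}(a) to $\psi(x,y)=u(x,y-1)$ and $\varphi=u$ on the sites with $y\ge\frac32$. The two functions agree on the row $y=\frac12$ and on the vertical sides, and $\psi\le0=\varphi$ on the top side. Hence $D\ge0$. (For $m=1$ this is just \eqref{eq:apriori}.)

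The inequality $D(x)\le1$ says that $v(x,\frac32)\le v(x,\fra12)$. We first show that $v$ is weakly decreasing along the staircase
$$z_0=(\tfrac12,\tfrac12),\quad z_1=(\tfrac32,\tfrac12),\quad z_2=(\tfrac32,\tfrac32),\quad\ldots,\quad z_{2m-1}=(X,X-1).$$
Suppose that $v(z_j)<v(z_{j+1})$. Take a path from $z_j$ to $\partial V$ with $v\le v(z_j)$, and one from $z_{j+1}$ to $\partial V$ with $v\ge v(z_{j+1})$; the latter is a single point if $z_{j+1}\in\partial V$. Using the symmetries of the square, fold both into the triangle $0<y\le x$. They remain disjoint, and they end at points $(X,y_1)$ and $(X,y_2)$, respectively. Since $v(X,y_1)<v(X,y_2)$ we have $y_1>y_2$. So the endpoints alternate around the triangle, which is impossible.

Now let $U$ be the set of sites with $\frac32\le y<x$. The inequality $v(x,y)\le v(x,y-1)$ holds on $\partial U$. Indeed, it holds on the diagonal by the preceding paragraph, on the row $y=\frac12$ by symmetry, and on the side $x=X$ by the boundary values. Lemma~\ref{lem:compare}(a), with $\psi=u$ and $\varphi=q(x)+q(y)+v(x,y-1)$, extends it to $U$. Together with the diagonal case $x=\frac32$, this proves $D(x)\le1$ for $x\ge\frac32$. Finally $v(\frac12,\frac32)=v(z_1)\le v(z_0)$, and $D(-x)=D(x)$.
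\end{proof}

\begin{theorem}\label{thm:cross}
For every $m\ge1$, deleting the middle row and the middle column of $I_{2m+1,2m+1}$ leaves $I_{2m,2m}$. The center of $I_{2m+1,2m+1}$ has height $0$. Each other site of the cross has the same height as its two neighbors off the cross, or one less.
\end{theorem}

\begin{proof}
Let $u$ and $I$ belong to the square of side $2m$. For an integer $j$ let $\iota(j)=\max(|j|-\frac12,\frac12)$. On the square of side $2m+1$ and its boundary define $u'(j,k)=u(\iota(j),\iota(k))$, and put $I'=\Delta u'$. Then $u'$ vanishes on the boundary, $I'(0,0)=0$, and for $j,k\ne0$ we have
$$I'(j,k)=I(\iota(j),\iota(k)),\qquad I'(j,0)=I'(0,j)=I(\iota(j),\tfrac12)-D(\iota(j)).$$
Two adjacent 0s form a forbidden set, so $I(x,\frac12)=I(x,-\frac12)\ge1$. By Lemma~\ref{lem:D}, $I'$ is therefore a stable configuration with the stated properties. It remains to show that it is recurrent.

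Suppose $S$ is forbidden for $I'$. A union of forbidden sets is forbidden, so we may assume that $S$ has all the symmetries of the square. If $S$ has a site off the cross, delete the cross and close up the gaps. A site of $S$ that loses a neighbor on the cross gains its own mirror image as a neighbor, so we obtain a forbidden set for $I$. If $S$ lies in the cross, then $J=\{j>0:(j,0)\in S\}$ is non-empty. Let $S'=\{(\pm\iota(j),\pm\frac12):j\in J\}$. For $j\in J$,
$$\deg_{S'}(\iota(j),\tfrac12)\ge\deg_S(j,0)+1>I'(j,0)+1\ge I(\iota(j),\tfrac12),$$
so $S'$ is forbidden for $I$. Both cases contradict the recurrence of $I$.
\end{proof}

\section{Hexagons, octagons, and a tiling of the rectangle}\label{sec:tiling}

Our aim in this section is to construct a function on a rectangle that vanishes on the boundary and has Hessian $\one+A$ almost everywhere, with $A$ as in Corollary~\ref{cor:extreme}. We subtract $(x^2+y^2)/2$ and build the graph of the gradient $(\xi,\eta)$ of what is left, out of triangles in $\RR^4$.

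\subsection{Planes and circles}\label{sec:planes}

Identify $(x,y,\xi,\eta)\in\RR^4$ with
$$Z=(Z_1,Z_2)=(y+ix,\,-\xi-i\eta)\in\CC^2.$$
The \emph{projection} of $Z$ is $p=x+iy$. For $Z\neq0$ put $\pi(Z)=-2iZ_2/Z_1\in\CC\cup\{\infty\}$. The graph of $A(\zeta,r)$ is the real plane $L(\zeta,r)$ of vectors $Z(p)=(i\bar p,-(rp+\zeta\bar p)/2)$. Direct computation gives
\begin{equation}\label{eq:planes}
\pi(Z(p))=\zeta+rp/\bar p,\qquad\det(Z(p),Z(p'))=r\Im(\bar pp'),
\end{equation}
and $iL(\zeta,r)=L(\zeta,-r)$. Write $L_C$ for the graph of $A_C$, so that $\pi$ maps the non-zero vectors of $L_C$ onto $C$. For the line $C_\infty=\{\Re\zeta=2\}$ we let $L_{C_\infty}$ be the plane $\{x=0,\ \eta=-y\}$, which $\pi$ maps onto $C_\infty\cup\{\infty\}$.

A \emph{tile with label $C$} is an oriented triangle in $\RR^4$ with consecutive edges $Z,Z'\in L_C$ satisfying $\det(Z,Z')>0$. By \eqref{eq:planes}, a tile labeled by a circle projects to a counterclockwise triangle.

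We treat polygons as chains, so that a segment cancels the same segment traversed backwards. To \emph{subdivide} a closed polygon is to write it as a sum of other closed polygons and boundaries of tiles. Triangles and hexagons that degenerate to a point are discarded.

\subsection{Hexagons}\label{sec:hex}

Indices in this subsection are taken modulo 3.

\begin{definition}\label{def:hex}
A \emph{hexagon} $\Hex(e_1,e_2,e_3)$ is a closed polygon with successive edges
$$e_1,\ ie_2,\ e_2,\ ie_3,\ e_3,\ ie_1,$$
where $e_1+e_2+e_3=0$ and $\det(e_1,ie_2)>0$. Its $j$-th \emph{side} is the pair of edges $e_j,ie_{j+1}$. We require that:
\begin{itemize}
\item $e_j,ie_{j+1}\in L_{C_j}$, where $C_1,C_2,C_3$ are mutually tangent members of $\BB$, each a circle or $C_\infty$;
\item the arcs $\{\pi(ae_j+bie_{j+1}):a,b>0\}\subset C_j$ are the sides of an interstice.
\end{itemize}
Its \emph{energy} is $|e_1|^2+|e_2|^2+|e_3|^2$.
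\end{definition}

Note that $\det(e_j,ie_{j+1})$ does not depend on $j$. Let $P_j$ be the initial point of side $j$, and let $c_j=e_j+ie_{j+1}$. The $j$-th \emph{child} of the hexagon is
$$\Hex(e_j/3,\,-ic_j/3,\,c_{j-1}/3),\qquad\text{started at }P_j.$$

\begin{lemma}\label{lem:hex}
The children of a hexagon are hexagons, and their total energy is at most $0.95$ times its energy. A hexagon is subdivided into its children and three tiles, the $j$-th of which has label $C_j$, starts at $P_j+e_j/3$, and has edges $\frac23e_j,\frac23ie_{j+1},-\frac23c_j$.
\end{lemma}

\begin{proof}
We have $e_j-ic_j+c_{j-1}=e_j+e_{j+1}+e_{j-1}=0$ and $\det(e_j,c_j)=\det(e_j,ie_{j+1})>0$. The edges of child $j$, multiplied by 3, are
$$e_j,\ c_j,\ -ic_j,\ ic_{j-1},\ c_{j-1},\ ie_j.$$
Its third edge starts at $P_j+(e_j+c_j)/3$, which is where the fourth edge of child $j+1$ ends, so these two edges cancel. What remains between $P_j$ and $P_{j+1}$ is the path with edges $e_j/3,\,2c_j/3,\,ie_{j+1}/3$. This differs from side $j$ by the boundary of the $j$-th tile.

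Let $\varpi=e^{2\pi i/3}$. We can write $e_j=\varpi^jE+\varpi^{-j}E'$ for a basis $E,E'$ of $\CC^2$, and then
$$c_j=(1+i\varpi)\varpi^jE+(1+i\varpi^{-1})\varpi^{-j}E',\qquad|1+i\varpi^{\pm1}|^2=2\mp\sqrt3.$$
Hence $\sum|c_j|^2\le(2+\sqrt3)\sum|e_j|^2$, and the energy is multiplied by at most $(5+2\sqrt3)/9<0.95$.

It remains to find the labels of the children. Let $\Pi$ be the real span of the $c_j$. The ratio of the coordinates in the basis $E,E'$ differs from $\pi$ by a M\"obius transformation. In terms of this ratio the $C_j$ touch at the cube roots of unity, so they have radius $\sqrt3$ and centers of modulus 2. The image of $\Pi$ is the circle of radius $2-\sqrt3$ about the origin, which is tangent to all three. Thus the image $C$ of $\Pi$ under $\pi$ touches $C_j$ at $\pi(c_j)$. These points lie on the sides of the interstice, so $C$ is the inscribed circle and belongs to $\BB$.

As $C$ is bounded, $\Pi$ is the graph of a real-linear map. Since $\det(c_1,c_2)=-\det(e_1,ie_2)$ is real, this map is symmetric, and so $\Pi=L(\zeta,r)$, where $\zeta$ is the center of $C$ and $r=\pm r(C)$. Choose $j$ such that $C_j$ is a circle, with center $\zeta_j$. The planes $\Pi$ and $L_{C_j}$ share the vector $c_j$, so $A(\zeta,r)-A_{C_j}$ is singular, that is, $|\zeta-\zeta_j|=|r-r(C_j)|$. The tangency is external, so $r=-r(C)$ and $i\Pi=L_C$.

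Therefore the sides of child $j$ have labels $C_j,C,C_{j-1}$. Its arcs on $C_j$ and $C_{j-1}$ are parts of the old arcs. Its arc on $C$ comes from the vectors $bc_{j-1}-ac_j$ with $a,b>0$, so it avoids $\pi(c_{j+1})=\pi(c_{j-1}+c_j)$. These three arcs bound one of the three new interstices.
\end{proof}

\subsection{Octagons}\label{sec:oct}

A \emph{Farey pair} $(f,g)$ is a pair of vectors obtained from $((1,0),(0,1))$ by repeatedly replacing $(f,g)$ with $(f,f+g)$ or $(f+g,g)$. Every Farey pair has $\det(f,g)=1$. For a vector $f=(j,k)$ that occurs in such a pair, define a real-linear map $f^*:\RR^2\to\CC^2$ by
$$f^*(b)=b-i\det(f,b)\,f.$$
This map preserves determinants. If $j\ge1$, its image is the plane $\xi=x/j^2-ky/j$, $\eta=-kx/j$. That plane is $L_{C_f}$, where $C_f$ is the circle with center $j^{-2}-2ik/j$ and radius $j^{-2}$. If $f=(0,1)$ the image is $L_{C_\infty}$, and we put $C_f=C_\infty$. The $C_f$ are the Ford circles along the imaginary axis, scaled by 2. For a Farey pair, $C_{f+g}$ is tangent to $C_f$, $C_g$ and the imaginary axis, and all of these belong to $\BB$.

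Let $\mu(Z)=i\bar Z$. This is the reflection that exchanges $x$ with $y$ and $\xi$ with $\eta$.

\begin{definition}\label{def:oct}
Let $(f,g)$ be a Farey pair and $\alpha,\beta\in\RR$, and put
$$s=\ell\alpha+\beta,\qquad t=\alpha+\ell\beta,\qquad\tilde s=\ell\alpha-\beta,\qquad\tilde t=\alpha-\ell\beta.$$
The \emph{right path} has successive edges
$$f^*((\tilde s-t)f),\qquad f^*(-sg),\qquad g^*(tf),\qquad g^*((s+\tilde t)g).$$
The edges of the \emph{left path} are obtained from these by changing the sign of $\beta$ and applying $\mu$. The edges of either path sum to $(\tilde s+is)f+(\tilde t+it)g$. The \emph{octagon} $\Oct(f,g;\alpha,\beta)$ is the right path minus the left path, both started at the same point. Its \emph{energy} is
$$\alpha^2(|f|+2|g|)^2+\beta^2(2|f|+|g|)^2.$$
\end{definition}

Define
$$\delta=\frac1{3+2\ell},\qquad\kappa=1-\ell-\delta,\qquad\lambda=1-2\delta.$$
From $0.583<\ell<0.584$ we get $0<\kappa<0.18$ and $0<\lambda<0.53$. We have
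\begin{equation}\label{eq:eigen}
\ell-1+3\delta=\ell\lambda\qquad\text{and}\qquad\ell-2\delta=\ell\kappa.
\end{equation}
The first identity restates the definition of $\delta$. The second says that $\delta=\ell^2/(2-\ell)$, which is Equation~\eqref{eq:cubic}.

Let $h=f+g$. The \emph{children} of $\Oct(f,g;\alpha,\beta)$ are
$$\Oct(f,h;\kappa\alpha,\lambda\beta)\qquad\text{and}\qquad\Oct(h,g;\lambda\alpha,\kappa\beta).$$
The first starts where its parent starts, and the second starts where the two paths of the first end.

\begin{lemma}\label{lem:oct}
Let $d=\delta(\alpha+\beta)$, $\tilde d=\delta(\alpha-\beta)$ and $m=s-t+2\tilde d$. The right path of $\Oct(f,g;\alpha,\beta)$ is the sum of the right paths of its children, the hexagon
$$\Hex\big(d(if-h),\ d(f+ig),\ d(g-ih)\big),$$
and the boundaries of three tiles with labels $C_f,C_g,C_h$. The edges of these tiles are the images of $cf,\,cg,\,-ch$ under $f^*,g^*,h^*$, with $c=d-s$, $c=t-d$ and $c=m$, respectively. The total energy of the children is at most $0.95$ times that of their parent.
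\end{lemma}

\begin{proof}
Mark the parameters of the two children by one and two primes. By \eqref{eq:eigen},
\begin{align*}
s'&=s-2d,&t'&=t-s+d-2\tilde d=d-m,\\
t''&=t-2d,&s''&=s-t+d+2\tilde d=d+m.
\end{align*}
Changing the sign of $\beta$ gives the formulas for the parameters with a tilde. In particular $\tilde s'=\tilde s-2\tilde d$, $\tilde t''=\tilde t-2\tilde d$ and $\tilde t'+\tilde s''=2\tilde d$. The edges of the hexagon can be written as
$$f^*(-dh),\ f^*(-dg),\quad g^*(df),\ g^*(dh),\quad h^*(dg),\ h^*(-df).$$
We start it at the end of the second edge of the first child's right path. We check the claim in each of the three planes, omitting the maps $f^*,g^*,h^*$ from the notation.

\emph{Label $C_h$.} The last two edges of the first child, the first two of the second child, and the last two of the hexagon are
$$t'f,\quad(s'+\tilde t')h,\quad(\tilde s''-t'')h,\quad-s''g,\quad dg,\quad-df.$$
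Here $s'+\tilde t'+\tilde s''-t''=m$. These edges therefore close up, and they reduce to the triangle $-mf,\,mh,\,-mg$. This is the boundary of the third tile, reversed. It also follows that the third side of the hexagon starts at the end of the second edge of the second child.

\emph{Label $C_f$.} The first two edges of the first child and the first two of the hexagon combine to $(\tilde s'-t')f,\,(d-s)h,\,-dg$. Since $\tilde s'-t'=\tilde s-t-(d-s)$, this path differs from the parent's $(\tilde s-t)f,\,-sg$ by the boundary of the first tile.

\emph{Label $C_g$.} The middle two edges of the hexagon and the last two of the second child combine to $df,\,(t-d)h,\,(s''+\tilde t'')g$. Since $s''+\tilde t''=s+\tilde t-(t-d)$, this path differs from the parent's $tf,\,(s+\tilde t)g$ by the boundary of the second tile.

The hexagon has $e_1+e_2+e_3=0$ and $\det(e_1,ie_2)=d^2$. Its arcs avoid the points $\pi(f),\pi(g),\pi(h)$ at which $C_f,C_g,C_h$ touch the imaginary axis. They therefore bound the interstice between $C_f,C_g,C_h$, and Definition~\ref{def:hex} is satisfied if $d\ne0$.

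Finally, $|f|+2|h|\le3(|f|+2|g|)$ and $|h|+2|g|\le\frac32(|f|+2|g|)$. So the first term of the energy is multiplied by at most $9\kappa^2+\frac94\lambda^2<0.95$, and by symmetry so is the second.
\end{proof}

Applying Lemma~\ref{lem:oct} with $-\beta$ and reflecting by $\mu$ deals with the left path. An octagon is thus subdivided into two octagons, two hexagons and six tiles. Here and below, mirror images of hexagons, octagons and tiles go by the same names, and are subdivided by the mirrored rules. Each reflection is accompanied by a reversal of orientation. A reflected tile thus still projects counterclockwise, and its label is a mirror image of the original label.

\subsection{The tiling}\label{sec:thetiling}

For $w\ge1$ let $R_w=(-w,w)\times(-1,1)$, and put
\begin{equation}\label{eq:a}
a_1=w-\frac{\ell(w+1)}2+\frac{w-1}{2\ell},\qquad a_2=1-\frac{\ell(w+1)}2-\frac{w-1}{2\ell}.
\end{equation}
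Then $a_2=0$ exactly when $w$ is the number $w_*$ in \eqref{eq:wstar}. Suppose for now that $1\le w\le w_*$, so that $0<a_1<w$ and $0\le a_2<1$. The \emph{central block} is $K_w=[-a_1,a_1]\times[-a_2,a_2]$. We place it in the plane $\xi=\eta=0$ and orient it counterclockwise.

The \emph{initial octagon} has
$$f=(1,0),\qquad g=(0,1),\qquad\alpha=\frac{w+1}2,\qquad\beta=\frac{1-w}{2\ell},$$
and starts at the corner $(a_1,a_2,0,0)$ of $K_w$. Its parameters are $t=1$, $\tilde t=w$, $s=w-a_1$ and $\tilde s=1-a_2$. In the coordinates $(x,y,\xi,\eta)$, its two paths go from the starting point through
\begin{equation}\label{eq:initial}
\begin{aligned}
&(a_1,0,0,0),&&(w,0,s,0),&&(w,1,s,-1),&&(w,1,-w,-1),\\
&(0,a_2,0,0),&&(0,1,0,\tilde s),&&(w,1,-w,\tilde s),&&(w,1,-w,-1).
\end{aligned}
\end{equation}
Reflect it into the other three quadrants, by changing the signs of $x$ and $\xi$ or of $y$ and $\eta$. Let $\Gamma$ be the sum of the four octagons and the boundary of $K_w$. The first edges of the paths cancel the boundary of $K_w$, and the second edges cancel in pairs. So $\Gamma$ projects to the boundary of $R_w$, and it lies in the four \emph{side planes}
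$$\{x=\pm w,\ \eta=-y\}\qquad\text{and}\qquad\{y=\pm1,\ \xi=-x\}.$$

Now subdivide the four octagons, then all the resulting octagons and hexagons, and so on. A label that is a line is always inherited, along with its affine plane, from the parent polygon. So the tiles labeled by lines lie in the side planes. We call the other tiles \emph{proper}.

\begin{example}\label{ex:first}
For the square we have $w=1$, $\alpha=1$, $\beta=0$ and $a_1=a_2=1-\ell$. Figure~\ref{fig:first} shows the projection of the first subdivision. The tiles labeled by $C_{(1,0)}$ and $C_{(1,1)}$ are right isosceles triangles with legs $\ell-\delta\approx0.343$ and $\ell-1+2\delta\approx0.063$. Both circles have radius 1, so these tiles will have density 3.
\end{example}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=6]
\def\half{
 \filldraw[fill=black!45] (0.417,0.343)--(0.417,0)--(0.76,0)--cycle;
 \filldraw[fill=black!45] (0.697,0.417)--(0.76,0.48)--(0.697,0.48)--cycle;
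 \draw (0.52,0.24)--(0.76,0)--(1,0)--(1,0.48)--(0.76,0.48)--cycle;
 \draw (0.697,0.697)--(0.697,0.48)--(1,0.48)--(1,1);}
\filldraw[fill=black!12] (0,0) rectangle (0.417,0.417);
\half
\begin{scope}[cm={0,1,1,0,(0,0)}]\half\end{scope}
\node at (0.21,0.21){$K_1$};
\node at (0.52,0.52){\small$\Oct$};
\node at (0.84,0.84){\small$\Oct$};
\node at (0.8,0.24){\small$\Hex$};
\node at (0.24,0.8){\small$\Hex$};
\end{tikzpicture}
\caption{One quadrant of the square after the first subdivision, with the proper tiles in dark gray. Some edges of the polygons become collinear or vanish in the projection.}\label{fig:first}
\end{figure}

\begin{prop}\label{pro:tiling}
Let $1\le w\le w_*$. The block $K_w$ and the projections of the proper tiles partition $R_w$, up to a set of measure zero. There is a Lipschitz function $u_w$ on $\RR^2$, vanishing outside $R_w$, with the following properties:
\begin{enumerate}
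\item[(a)] its Hessian is $\one$ inside $K_w$, and is $\one+A_C$ inside the projection of each proper tile with label $C$;
\item[(b)] its distributional Laplacian in $R_w$ is a bounded function;
\item[(c)] the function $v_w=u_w-(x^2+y^2)/2$ is constant on $K_w$, and
\begin{align*}
v_w(x,0)&=v_w(0,0)+\tfrac12(x-a_1)^2&&\text{for }a_1\le x\le w,\\
v_w(0,y)&=v_w(0,0)+\tfrac12(y-a_2)^2&&\text{for }a_2\le y\le1.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
The energy of a hexagon created in Lemma~\ref{lem:oct} is at most a constant times that of its parent octagon. By Lemmas~\ref{lem:hex} and \ref{lem:oct}, the polygons left after $k$ rounds of subdivision thus have total energy $O((k+1)0.95^k)$. The length of a polygon, and of every piece made from it in one round, is at most a constant times the square root of its energy. Hence the whole construction stays in a bounded part of $\RR^4$.

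Let $\omega$ be a smooth 1-form on $\RR^4$. Its integral around a closed polygon in this bounded region is at most a constant times the square of the polygon's length. Applying Stokes' theorem and letting $k\to\infty$, we get
\begin{equation}\label{eq:stokes}
\sum_T\int_T\mathrm d\omega=\int_\Gamma\omega,
\end{equation}
where $T$ runs through $K_w$ and the tiles, in order of creation. We use this for three kinds of forms, in which $\psi(x,y)$ is a smooth function.

First let $\omega=\psi\,\mathrm dy$. Tiles in the side planes contribute nothing, and all others project counterclockwise. So the integrals of $\partial_x\psi$ over the projections sum to its integral over $R_w$. As $\partial_x\psi$ is an arbitrary smooth function, the projections partition $R_w$ up to measure zero. We may therefore regard $(\xi,\eta)$ as a bounded function on $R_w$, defined almost everywhere and affine on each piece.

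Next let $\omega=\psi\theta$, where $\theta=(\xi+x)\,\mathrm dx+(\eta+y)\,\mathrm dy$. The form $\theta$ vanishes on the side planes, and $\mathrm d\theta$ vanishes on the graph of a symmetric matrix. So \eqref{eq:stokes} reads $\int_{R_w}\mathrm d\psi\wedge\theta=0$. This says that the field $(\xi+x,\eta+y)$, extended by zero to $\RR^2$, has zero curl in the sense of distributions. It is thus the gradient of a Lipschitz function $u_w$ that vanishes outside $R_w$, and (a) follows.

Finally let $\omega=\psi\,(\xi\,\mathrm dy-\eta\,\mathrm dx)$, with $\psi$ compactly supported in $R_w$. Then \eqref{eq:stokes} says that the distributional divergence of $(\xi,\eta)$ is the function equal to 0 on $K_w$ and to $r(C)\le1$ on tiles with label $C$. This proves (b), and it follows that $u_w$ is $C^1$ in $R_w$.

For (c), consider the second edge of the first path in \eqref{eq:initial}, which consists of the points $(x,0,x-a_1,0)$. The first subdivision writes it as an edge of a proper tile plus an edge of a hexagon. Each later one turns two thirds of what is left into an edge of a proper tile. So every point of this edge with $x<w$ lies on a proper tile, and by continuity $\partial_xv_w(x,0)=x-a_1$. The same argument applies to the second path.
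\end{proof}

Now let $w>w_*$. By (c) and the boundary condition, $u_{w_*}(0,y)=y^2-1$, and by symmetry $\partial_xu_{w_*}(0,y)=0$. We cut $R_{w_*}$ along the $y$-axis and insert the \emph{band} $K_w=[w_*-w,w-w_*]\times[-1,1]$, setting
$$u_w(x,y)=u_{w_*}\big(\max(|x|-(w-w_*),0),\,y\big).$$
The tiles move with the two halves. Since the gradients match along the cuts, (b) still holds. Inside the band, $u_w=y^2-1$ has Hessian $\one+\operatorname{diag}(-1,1)$.

\begin{definition}\label{def:shape}
For $w\ge1$, the \emph{limit shape} is the function $\rho_w=\Delta u_w$ on $R_w$. It equals 2 on $K_w$, and it equals $2+r(C)$ on the projection of each proper tile with label $C$.
\end{definition}

\section{The limit of the identity}\label{sec:limit}

For the rest of the paper we let $N\to\infty$ with $M/N\to w\in[1,\infty)$, and we put $n=N/2$. For $p\in\RR^2$, let $[np]$ be a lattice point nearest to $np$.

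The two cases in the next proof follow the convergence argument of Pegden and Smart~\cite{ps}. We give them in full, since with an explicit candidate for the limit they need nothing beyond Corollary~\ref{cor:extreme}.

\begin{theorem}\label{thm:limit}
The functions $n^{-2}u([np])$ converge uniformly to $u_w(p)$. For every integrable function $\psi$ on $R_w$,
$$\int_{R_w}\psi(p)\,I_{M,N}([np])\,\mathrm dp\ \longrightarrow\ \int_{R_w}\psi(p)\,\rho_w(p)\,\mathrm dp,$$
where $I_{M,N}$ is taken to be zero outside $V$.
\end{theorem}

\begin{proof}
By \eqref{eq:apriori}, $-3X\le u\le0$ at sites next to $\partial V$. For a unit lattice vector $e$, apply Lemma~\ref{lem:compare}(a) on $V\cap(V-e)$ to $u$ and $u(\cdot+e)+3X$. This shows that $u$ changes by at most $3X$ along any edge. So every subsequence of the functions $n^{-2}u([np])$ has a further subsequence that converges uniformly. The limit $u_\infty$ is Lipschitz and vanishes outside $R_w$. In $R_w$ its Laplacian is the weak-$*$ limit of $I([np])$, and so is bounded. It suffices to show that $F=u_\infty-u_w$ is zero.

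The Laplacian of $F$ is bounded in $R_w$, so $F\in W^{2,3}_{\mathrm{loc}}(R_w)$ by the Calder\'on--Zygmund estimate. We use the fact that the gradient of such a function of two variables maps null sets to null sets~\cite{bony}. Call a point \emph{regular} if it is interior to $K_w$ or to the projection of a proper tile. Almost every point of $R_w$ is regular. Near a regular point $u_w$ is quadratic with Hessian $\one+A$, where $A$ is as in Corollary~\ref{cor:extreme}.

\emph{Suppose that $F>0$ somewhere.} Fix a small $\varepsilon>0$. For all sufficiently small $k\in\RR^2$, the function $F(p)+\varepsilon|p|^2-k\cdot p$ attains its maximum over the closed rectangle at an interior point, where $\nabla(F+\varepsilon|p|^2)=k$. These points cannot all lie in a null set, so one of them, $p_0$, is regular. Hence there is a quadratic polynomial $Q$ with Hessian $\one+A$, and a small $\tau>0$, such that
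$$u_\infty(p_0)=Q(p_0),\qquad u_\infty(p)\le Q(p)-\varepsilon|p-p_0|^2\quad\text{for }|p-p_0|\le2\tau.$$
Take a function $o$ showing that $A$ is admissible. Translating it and adding an affine function with integer coefficients, we obtain integer-valued functions $\varphi_n$ with $\Delta\varphi_n\le3$ such that $n^{-2}\varphi_n([np])\to Q(p)-\varepsilon\tau^2/2$ locally uniformly. Let $U$ be the lattice disc with center $[np_0]$ and radius $\tau n$. For large $n$ we have $u\le\varphi_n$ on $\partial U$, but $u>\varphi_n$ at the center. This contradicts Lemma~\ref{lem:compare}(a).

\emph{Suppose that $F<0$ somewhere.} Arguing in the same way with the minima of $F-2\varepsilon|p|^2-k\cdot p$, we find a regular point $p_0$ and a quadratic polynomial $Q$ with Hessian $H=\one+A+\varepsilon\one$ such that
$$u_\infty(p_0)=Q(p_0),\qquad u_\infty(p)\ge Q(p)+\varepsilon|p-p_0|^2\quad\text{for }|p-p_0|\le2\tau.$$
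Let $\gamma=n\nabla Q(p_0)$. For $z\in\ZZ^2$ with $|z|\le\tau n$ define
$$\varphi(z)=u([np_0]+z)-u([np_0]),\qquad E(z)=\varphi(z)-\tfrac12z^THz-\gamma\cdot z.$$
Then $E(0)=0$. Fix $n$ so large that $E(z)>2\tau n+2$ whenever $\tau n-1\le|z|\le\tau n$, which is possible since $E(z)\ge(\varepsilon\tau^2-o(1))n^2$ there. For $b\in\ZZ^2$ choose $k_b\in\ZZ^2$ within distance 1 of $Hb-\gamma$, and put
$$\varphi_b(z)=\varphi(z-b)+k_b\cdot(z-b)+\lfloor\tfrac12b^THb\rfloor,\qquad o(z)=\min_{|z-b|\le\tau n}\varphi_b(z).$$
The quantity $\varphi_b(z)-\frac12z^THz$ differs from $E(z-b)$ by at most $\tau n+1$. So $o(z)-\frac12z^THz$ is bounded, and any $b$ attaining the minimum at $z$ has $|z-b|<\tau n-1$. For this $b$ we have $o\le\varphi_b$ at the neighbors of $z$, whence $\Delta o(z)\le\Delta\varphi_b(z)\le3$. Thus $A+\varepsilon\one$ is admissible, contradicting Corollary~\ref{cor:extreme}.
\end{proof}

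\begin{corollary}\label{cor:mean}
The mean height of the identity on the $N\times N$ grid tends to
$$\frac{3(1+\ell)}2-\frac1{14(1+\ell)}=2.3296\ldots.$$
\end{corollary}

\begin{proof}
Take $w=1$ and $\omega=\xi\,\mathrm dy-\eta\,\mathrm dx$ in \eqref{eq:stokes}. By \eqref{eq:initial} the right-hand side is $8\ell$. Since $\mathrm d\omega=\Re(\mathrm dZ_1\wedge\mathrm dZ_2)$, each tile contributes half the determinant of two consecutive edges, and the proper tiles together contribute $\int(\rho_1-2)$. So the mean of $\rho_1$ is $2+2\ell-\Sigma$, where $\Sigma$ is the sum of the determinants of the tiles lying over one of the eight half-sides of the square.

The octagons that meet this half-side have $\alpha=\lambda^k$ for $k\ge0$. Each produces such a tile with determinant $(1-\delta)^2\lambda^{2k}$, and a hexagon with determinant $\delta^2\lambda^{2k}$. By Lemma~\ref{lem:hex}, the tiles produced along one side of a hexagon have total determinant $\frac49\sum_{j\ge0}(\frac29)^j=\frac47$ times that of the hexagon. Using $1-\lambda^2=4\delta(1-\delta)$ and $(1-\delta)/\delta=2+2\ell$, we get
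$$\Sigma=\frac{(1-\delta)^2+\frac47\delta^2}{1-\lambda^2}=\frac{1+\ell}2+\frac1{14(1+\ell)},$$
and the formula follows.
\end{proof}

\section{The central block of 2s}\label{sec:block}

Theorem~\ref{thm:limit} says that the average height in $K_w$ tends to 2. We now show that, away from the edges of the block, every height is exactly 2.

For a lattice abscissa (or ordinate) $b>0$, let
$$P_b(x)=\binom{\max(|x|-b,0)+1}2.$$
This function is integer-valued, vanishes for $|x|\le b$, and has second differences at most 1.

\begin{theorem}\label{thm:block}
Let $N\to\infty$ with $M/N\to w\ge1$.
\begin{enumerate}
\item[(a)] If $w<w_*$, and $M$ and $N$ are even, then $I_{M,N}=2$ at every site of a centered rectangle of width $(a_1+o(1))N$ and height $(a_2+o(1))N$, with $a_1,a_2$ as in \eqref{eq:a}. For a square grid, $a_1=a_2=1-\ell$.
\item[(b)] If $w>w_*$, then $I_{M,N}=2$ at every site of the middle $(w-w_*+o(1))N$ columns.
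\end{enumerate}
These dimensions are best possible.
\end{theorem}

\begin{proof}
The last assertion follows from Theorem~\ref{thm:limit}, because $\rho_w>2$ almost everywhere outside $K_w$.

(a) Let $v_0$ be the value of the reduced potential $v$ at the four central sites. Let $b_1\le X$ and $b_2\le Y$ be the largest half-integers with
$$P_{b_1}(X)\ge v(X,\tfrac12)-v_0,\qquad P_{b_2}(Y)\ge v(\tfrac12,Y)-v_0.$$
By Theorem~\ref{thm:limit} and Proposition~\ref{pro:tiling}(c), the right-hand sides are asymptotic to $\frac12(w-a_1)^2n^2$ and $\frac12(1-a_2)^2n^2$. So $b_1$ and $b_2$ exist for large $n$, with $b_1/n\to a_1$ and $b_2/n\to a_2$. Let $B_j$ be the set of sites with $|x|\le b_1-j$ and $|y|\le b_2-j$.

We first show that $v\le v_0$ on $B_0$. Suppose that $z\in B_0$ has $v(z)>v_0$, and let $U$ be its component in $\{z'\in V:v(z')>v_0\}$. On the vertical sides of $\partial V$ we have $v\le v_0+P_{b_1}(x)$. If $\partial U$ had no point on a horizontal side with $v>v_0$, then Lemma~\ref{lem:compare}(a) with $\psi=u$ and $\varphi=q(x)+q(y)+v_0+P_{b_1}(x)$ would give $v(z)\le v_0$. So $\partial U$ has such a point, and likewise it has one on a vertical side. Folding into the first quadrant, we obtain a path with $v>v_0$ from a point $(X,y_1)$ to a point $(x_1,Y)$.

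By Lemma~\ref{lem:paths} there is also a path in this quadrant from $(\frac12,\frac12)$ to $\partial V$ with $v\le v_0$. Since $v$ decreases along $\partial V$ towards the corner, this path ends on the part of $\partial V$ that runs from $(X,y_1)$ past the corner to $(x_1,Y)$. The two paths are disjoint and their endpoints alternate, which is impossible.

Call a site \emph{low} if $v<v_0$ there. By what we have shown, a site of $B_1$ that is not low and has $k$ low neighbors has height at most $2-k$. We claim that $B_1$ contains no rectangle of width two, horizontal or vertical, such that the two sites at each of its ends are low while some site in it is not. Indeed, let $S$ be the set of its sites that are not low. Each site of $S$ has three neighbors in the rectangle. If $k$ of these are low, then its height is at most $2-k$, while $\deg_S=3-k$. So $S$ would be forbidden.

If a site of $B_1$ in the two middle rows were low, then it and its three mirror images would be the ends of such a rectangle, containing the central sites. So in $B_1$ the two middle rows have no low sites, and neither do the two middle columns. If two horizontally adjacent sites of $B_1$ were low, then they and their mirror images in the $x$-axis would be the ends of such a rectangle, crossing the middle rows. Vertically adjacent low sites are excluded in the same way. A low site in $B_2$ would therefore have four neighbors with $v=v_0$, and height at least 6. Hence $v=v_0$ on $B_2$, and $I=2$ on $B_3$.

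(b) This time let $v=u-(y^2-Y^2)$. This function is integer-valued and satisfies $I=2+\Delta v$. It vanishes on the horizontal sides of $\partial V$ and is non-negative on the vertical sides, so $v\ge0$ by Lemma~\ref{lem:compare}(b). Let $x_0$ be a lattice abscissa nearest to $(w-w_*)n$. By Theorem~\ref{thm:limit} we have $\max_yv(\pm x_0,y)=o(n^2)$. So there is a lattice abscissa $b=x_0-o(n)$ for which $P_b(x_0)$ is at least this maximum. Lemma~\ref{lem:compare}(a), applied to $u$ and $y^2-Y^2+P_b(x)$ on the sites with $|x|<x_0$, gives $v\le P_b(x)$ there. Thus $v=0$ for $|x|\le b$, and $I=2$ for $|x|\le b-1$.
\end{proof}

In the central block of an even square $v$ is constant, so $D(x)=1$ there. The formulas in the proof of Theorem~\ref{thm:cross} now give the corresponding result for odd sides.

\begin{corollary}\label{cor:odd}
For odd $N\to\infty$, the identity $I_{N,N}$ has a central square of side $(1-\ell+o(1))N$ in which the center has height $0$, the other sites of the middle row and column have height $1$, and all remaining sites have height $2$.
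\end{corollary}

\begin{remark}
Our proof of convergence is by compactness, so it gives no rate for the $o(1)$ terms. Outside the central block we have determined the density on each tile, but not the individual heights. We have also not treated the analog of Theorem~\ref{thm:block}(a) for non-square rectangles with a side of odd length.
\end{remark}

\end{document}
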